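\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\detp}{{\det}'}

\begin{document}

\title{The determinant of the Laplacian on the conformal three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A basic spectral invariant of a closed Riemannian manifold is the $\zeta$-regularised determinant of its Laplacian. On the two-sphere, the round metric maximises this determinant among all metrics of the same area.

On the three-sphere, the round metric has been known since 1994 to be a local maximum in its conformal class, at fixed volume. We prove that it is the global maximum, and that the maximiser is unique up to M\"obius transformations. In odd dimensions there is no local formula for the determinant. We use instead an exact nonlocal formula, obtained by comparing the $\zeta$-function of a product $A^{1/2}BA^{1/2}$ with one in which the factors are separated.

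The same formula shows that, at fixed volume, the determinant is bounded above on every conformal class of every closed three-manifold.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}

The determinant of the Laplacian is among the few global spectral invariants for which extremal problems have been solved. Let $(X,g)$ be a closed connected Riemannian manifold, and let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the Laplace--Beltrami operator $\Delta_g\ge0$. The function $\zeta_g(z)=\sum_{k\ge1}\lambda_k^{-z}$ extends meromorphically to $\mathbb C$ and is regular at $0$. One sets
\[
\detp\Delta_g:=\exp(-\zeta_g'(0)).
\]

In two dimensions the situation is well understood. If $g_0$ is the round metric on $S^2$ and $g=e^{2w}g_0$ has area $4\pi$, then Polyakov's formula reads
\[
\log\detp\Delta_g-\log\detp\Delta_{g_0}=-\frac1{12\pi}\int_{S^2}\big(|\nabla w|^2+2w\big)\,dV_{g_0}.
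\]
Onofri \cite{On} proved that the right hand side is at most $0$. Osgood, Phillips and Sarnak \cite{OPS} showed that on every closed surface, at fixed area, the metrics of constant curvature maximise the determinant in their conformal class.

In three dimensions the determinant is not a local functional of the conformal factor. Richardson \cite{Ri} computed its second variation and found that the round metric on $S^3$ is a local maximum under conformal deformations of fixed volume. The global question remained: does the round metric on $S^3$ maximise $\detp\Delta_g$ among \emph{all} conformal metrics of the same volume?

We show that it does.

\subsection{The main results}

We prove three theorems (Theorems \ref{formula thm}, \ref{bound thm} and \ref{main thm}). The answer to the question above is Corollary \ref{main cor}.

Throughout, $(X,g_0)$ is a closed connected three-manifold, $\Delta=\Delta_{g_0}$, and $\sigma$ is the Riemannian measure normalised to have total mass $1$. Inner products and norms are those of $L_2(X,\sigma)$. We write a conformal metric as $g=u^4g_0$, with $u$ smooth and positive, and we set
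\[
q:=-\frac{\Delta u}{u},\qquad H:=\Delta+q.
\]
The operator $H$ is non-negative and its kernel is spanned by $u$. Our method is to compare $H$ with an auxiliary operator which we are free to choose.

\begin{defi}\label{model def}
A \emph{model operator} is a positive definite operator $M=\Delta+\kappa+F$, where $\kappa\ge0$ and $F$ is a real linear combination of finitely many eigenprojections of $\Delta$. Its \emph{mass} is the smooth function $\mu_M$ determined by
\[
\int_Xf\mu_M\,d\sigma=\Tr(fM^{-1-z})\big|_{z=0},\qquad f\in C^\infty(X).
\]
\end{defi}

The right hand side is defined by analytic continuation (see Subsection \ref{zeta subsection}). Let
\[
\phi(\nu):=\nu-1-\log\nu\ge0,\qquad\nu>0.
\]
The first theorem takes the place of Polyakov's formula.

\begin{thm}\label{formula thm}
For every model operator $M$ there is a constant $C_M$ such that, for every $g=u^4g_0$,
\begin{equation}\label{formula eq}
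\log\detp\Delta_g=C_M+\int_Xq\mu_M\,d\sigma+\log\frac{\int_Xu^6\,d\sigma}{\langle Mu,u\rangle}-\sum_{j\ge1}\phi(\nu_j).
\end{equation}
Here $\nu_1,\nu_2,\ldots$ are the nonzero eigenvalues of $M^{-1/2}HM^{-1/2}$, repeated according to multiplicity.
\end{thm}

The last term of \eqref{formula eq} is nonlocal, but it has a sign. Discarding it already gives a result which needs no assumption on the topology or on the Yamabe constant.

\begin{thm}\label{bound thm}
For every closed connected Riemannian three-manifold $(X,g_0)$ there is a constant $C$ such that $\detp\Delta_g\le C\Vol(g)^{2/3}$ for all metrics $g$ conformal to $g_0$.
\end{thm}

For the sharp result on the sphere we keep four terms of the sum. Let $\overline R_g:=\Vol(g)^{-1}\int R_g\,dV_g$ be the mean scalar curvature. The product $\overline R_g\detp\Delta_g$ is unchanged when $g$ is multiplied by a constant.

\begin{thm}\label{main thm}
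Let $g_0$ be the metric of the unit sphere $S^3$. For every metric $g$ conformal to $g_0$,
\[
\overline R_g\,\detp\Delta_g\le6\,\detp\Delta_{g_0}.
\]
Equality holds if and only if $g$ is a constant multiple of the pullback of $g_0$ by a M\"obius transformation.
\end{thm}

The sharp Sobolev inequality says that $\overline R_g\ge6$ whenever $\Vol(g)=\Vol(g_0)$. We therefore obtain the three-dimensional analogue of Onofri's theorem.

\begin{cor}\label{main cor}
Let $g$ be a metric on $S^3$ which is conformal to $g_0$ and has the same volume. Then
\[
\detp\Delta_g\le\detp\Delta_{g_0},
\]
with equality if and only if $g$ is the pullback of $g_0$ by a M\"obius transformation.
\end{cor}

Theorem \ref{main thm} is stronger than the corollary, since it bounds the ratio of the two determinants by $6/\overline R_g$. We make no global claim about metrics outside the conformal class of $g_0$.

\subsection{Context of this paper}

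The closest earlier results are those of Richardson \cite{Ri} and Okikiolu \cite{Ok}. Okikiolu extended the local maximality of the round $S^3$ to deformations which are not conformal. She also showed that the round sphere is a saddle point in dimensions $7,11,15,\ldots$, and that there are no local maxima in dimensions $5,9,13,\ldots$. These results come from the second variation. We know of no earlier global upper bound for $\detp\Delta_g$ on a three-dimensional conformal class.

Global results in higher dimensions have concerned conformally covariant operators in even dimensions, where a local formula exists. The determinant of the conformal Laplacian was treated on $S^4$ by Branson, Chang and Yang \cite{BCY}, and on $S^6$ by Branson \cite{Br}. In odd dimensions that determinant is a conformal invariant when the operator is invertible \cite{BO,PR}. The extremal problem on $S^3$ is thus a problem about $\Delta_g$ itself.

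Theorem \ref{comparison thm} resembles a step in the proof of the Connes character formula by Sukochev and Zanin \cite[Sections 5.2 and 5.4]{SZ}, which develops a lemma of Connes, Sukochev and Zanin \cite{CSZ}; see \cite{Po} for a recent extension. They compare the $\zeta$-function of $A^{1/2}BA^{1/2}$ with the simpler function built from $B^zA^z$. An integral representation shows that the difference continues analytically past the leading pole, so the two functions have the same residue. Our comparison concerns a derivative at the origin. The theorem in \cite{SZ} does not reach the origin; we prove ours with a resolvent integral, whereas they use a double operator integral.

Several other ingredients are known. Lemma \ref{conformal lemma} is the conformal variation argument of \cite{BO,PR}. Identities between $\zeta$-regularised and Fredholm determinants, such as Corollary \ref{det cor}, appear in \cite{Fo,HL}. The balancing argument of Lemma \ref{balance lemma} is due to Hersch \cite{He}, and Frank and Lieb \cite{FL} used the trial functions $ux_i$ in their proof of the sharp Sobolev inequality.

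What is new is the use of the freedom in $M$. On $S^3$ we alter the two lowest eigenvalues of $\Delta$ so that the mass vanishes and $M$ still controls the Sobolev energy. The problem then reduces to an inequality for $4\times4$ matrices.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{prelim section} fixes notation and recalls the standard facts that we use.
\item Section \ref{comparison section} proves the comparison theorem and deduces Theorems \ref{formula thm} and \ref{bound thm}.
\item Section \ref{sphere section} proves Theorem \ref{main thm} and Corollary \ref{main cor}.
\item The appendix contains four elementary inequalities in one variable.
\end{itemize}

\section{Preliminaries}\label{prelim section}

\subsection{Operator ideals and determinants}

We write $\mathcal L_p$ and $\mathcal L_{p,\infty}$ for the Schatten and weak Schatten ideals. If $K\in\mathcal L_2$ is self-adjoint with eigenvalues $k_j$, then
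\[
{\det}_2(1+K):=\prod_j(1+k_j)e^{-k_j}.
\]
This is a continuous function of $K\in\mathcal L_2$ \cite[Chapter 9]{Si}. Let $\eta\otimes\eta$ denote the operator $\xi\mapsto\langle\xi,\eta\rangle\eta$. If $1+K$ is invertible, then
\begin{equation}\label{rank one}
{\det}_2(1+K+\eta\otimes\eta)={\det}_2(1+K)\,\big(1+\langle(1+K)^{-1}\eta,\eta\rangle\big)\,e^{-\|\eta\|^2}.
\end{equation}
For finite rank $K$ this is the matrix determinant lemma, and the general case follows by continuity.

\subsection{$\zeta$-functions in dimension three}\label{zeta subsection}

Let $P\ge0$ be a self-adjoint elliptic differential operator of second order on $X$, with smooth coefficients. We let $P^{-z}$ vanish on $\ker P$, and we set $\detp P:=\exp(-\frac d{dz}\Tr(P^{-z})|_{z=0})$. The prime is omitted when $P$ is invertible.

As $t\downarrow0$, the heat kernel of $P$ has an expansion
\begin{equation}\label{heat expansion}
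e^{-tP}(x,x)\sim\sum_{k\ge0}a_k(x)\,t^{k-3/2}.
\end{equation}
It holds in $C^\infty(X)$, and uniformly over compact smooth families of operators \cite[Chapter 2]{BGV}. Take the Mellin transform. For $f\in C^\infty(X)$, the function $\Tr(fP^{-z})$ extends meromorphically to $\mathbb C$, with poles only in $\{\frac32,\frac12,-\frac12,\ldots\}$. Since \eqref{heat expansion} has no constant term,
\begin{equation}\label{value at zero}
\Tr(fP^{-z})\big|_{z=0}=-\Tr(f\,\Pi_{\ker P}),
\end{equation}
where $\Pi_{\ker P}$ is the orthogonal projection onto the kernel.

If $M$ is a model operator, then $M^{-z}-(\Delta+\kappa)^{-z}$ is an entire family of finite rank operators with smooth kernels. Hence $\det M$ and $\mu_M$ are well defined. By Weyl's law the $k$th eigenvalue of $M$ is comparable to $k^{2/3}$, so
\begin{equation}\label{weyl}
M^{-s/2}\in\mathcal L_{3/s,\infty},\qquad s>0.
\end{equation}

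\subsection{Conformal changes of metric}

Integration by parts gives
\begin{equation}\label{ground state}
\langle H(uf),uf\rangle=\int_Xu^2|\nabla f|^2\,d\sigma,\qquad f\in C^\infty(X).
\end{equation}
Thus $H\ge0$ and $\ker H=\mathbb Cu$. For $g=u^4g_0$ we have $dV_g=u^6dV_{g_0}$ and $|\nabla f|_g^2\,dV_g=u^2|\nabla f|^2\,dV_{g_0}$. The map $f\mapsto u^3f$ therefore gives a unitary equivalence
\begin{equation}\label{equivalence}
\Delta_g\cong u^{-2}Hu^{-2}.
\end{equation}

Now let $X=S^3\subset\mathbb R^4$. The eigenvalues of $\Delta$ are $l(l+2)$, $l\ge0$, with multiplicities $(l+1)^2$. We denote the eigenprojections by $\Pi_l$. The functions $2x_1,\ldots,2x_4$ form an orthonormal basis of the range of $\Pi_1$, and $\nabla x_i\cdot\nabla x_j=\delta_{ij}-x_ix_j$.

Let $L:=\Delta+\frac34$ be the conformal Laplacian, so that $R_g=8u^{-5}Lu$. Setting
\[
\mathcal E(u):=\|u\|^2+\tfrac43\|\nabla u\|^2=\tfrac43\langle Lu,u\rangle,
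\]
we have
\begin{equation}\label{mean curvature}
\overline R_g=\frac{6\,\mathcal E(u)}{\int u^6\,d\sigma}.
\end{equation}
The sharp Sobolev inequality on $S^3$ \cite{Au,FL} is
\begin{equation}\label{sobolev}
\Big(\int u^6\,d\sigma\Big)^{1/3}\le\mathcal E(u).
\end{equation}

\section{Comparison of $\zeta$-functions and the determinant formula}\label{comparison section}

By \eqref{equivalence}, the Laplacian is a product of the form $A^{1/2}BA^{1/2}$, with $A=u^{-4}$ and $B=H$. In turn, $H$ is such a product with $A=M$. In this section we separate the factors in both products, starting with the second.

\subsection{The function $\Tr(B^{-z}A^{-z})-\Tr((A^{1/2}BA^{1/2})^{-z})$}

Let $M$ be a model operator. Let $W$ be a bounded self-adjoint operator such that $P:=M+W$ is positive definite. Set
\[
A:=M,\qquad K:=M^{-1/2}WM^{-1/2},\qquad B:=1+K.
\]
Then $P=A^{1/2}BA^{1/2}$ and $B$ is positive definite. By \eqref{weyl}, $K\in\mathcal L_2$.

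\begin{thm}\label{comparison thm}
The function
\[
z\mapsto\Tr(B^{-z}A^{-z})-\Tr\big((A^{1/2}BA^{1/2})^{-z}\big),\qquad\Re(z)>\tfrac32,
\]
continues analytically to the half-plane $\{\Re(z)>-\frac12\}$. The continuation is $O(z^2)$ as $z\to0$.
\end{thm}

We compare both terms with the function
\[
\Lambda(z):=\Tr(M^{-z})-z\Tr(WM^{-1-z}),\qquad\Re(z)>\tfrac32.
\]

\begin{lem}\label{separated lemma}
The function $\Tr(B^{-z}A^{-z})-\Lambda(z)$ continues analytically to $\{\Re(z)>-\frac12\}$. Near $0$ it equals $-z\log\det_2B+O(z^2)$.
\end{lem}

\begin{proof}
Let $f_z(k):=k^{-2}\big((1+k)^{-z}-1+zk\big)$. The spectrum of $K$ is a compact subset of $(-1,\infty)$, so $f_z(K)$ is an entire function of $z$ in the operator norm. We have $B^{-z}=1-zK+Kf_z(K)K$ and $\Tr(KM^{-z})=\Tr(WM^{-1-z})$. Hence
\[
\Tr(B^{-z}A^{-z})-\Lambda(z)=\Tr\big(M^{-z/2}K\cdot f_z(K)\cdot KM^{-z/2}\big).
\]
By \eqref{weyl} and the H\"older inequality, $KM^{-z/2}=M^{-1/2}WM^{-(1+z)/2}$ belongs to $\mathcal L_{3/(2+\Re(z)),\infty}$. It is therefore an $\mathcal L_2$-valued holomorphic function for $\Re(z)>-\frac12$. The same holds for $M^{-z/2}K$, and this gives the continuation.

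Finally, $k^2f_z(k)=z(k-\log(1+k))+O(z^2k^2)$, and $\Tr(K-\log(1+K))=-\log\det_2B$.
\end{proof}

\begin{lem}\label{product lemma}
The function $\Tr(P^{-z})-\Lambda(z)$ continues analytically to $\{\Re(z)>-\frac12\}$. Near $0$ it equals $-z\log\det_2B+O(z^2)$.
\end{lem}

\begin{proof}
Let $P_\theta:=M+\theta W$, and choose $c>0$ such that $P_\theta\ge2c$ for $0\le\theta\le1$. For large $\Re(z)$ we have $\partial_\theta\Tr(P_\theta^{-z})=-z\Tr(WP_\theta^{-1-z})$, and so
\begin{equation}\label{theta integral}
\Tr(P^{-z})-\Lambda(z)=-z\int_0^1\Tr\big(W(P_\theta^{-1-z}-M^{-1-z})\big)\,d\theta.
\end{equation}
The resolvent identity gives the integral representation
\[
P_\theta^{-1-z}-M^{-1-z}=\frac{\theta}{2\pi i}\int_{c+i\infty}^{c-i\infty}\lambda^{-1-z}(\lambda-P_\theta)^{-1}W(\lambda-M)^{-1}\,d\lambda.
\]
On the line of integration, uniformly in $\theta$,
\[
\|(\lambda-P_\theta)^{-1}\|_{\mathcal L_2}^2\le C\sum_{k\ge0}(|\lambda|+k^{2/3})^{-2}\le C'|\lambda|^{-1/2}.
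\]
The integrand thus has trace norm $O(|\lambda|^{-3/2-\Re(z)})$, locally uniformly in $z$. It follows that the right hand side of \eqref{theta integral} is holomorphic for $\Re(z)>-\frac12$.

At $z=0$ we have $P_\theta^{-1}-M^{-1}=-\theta M^{-1/2}K(1+\theta K)^{-1}M^{-1/2}$. So the derivative of \eqref{theta integral} at $0$ is
\[
\int_0^1\theta\Tr\big(K^2(1+\theta K)^{-1}\big)\,d\theta=\Tr\big(K-\log(1+K)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison thm}]
Subtract the function in Lemma \ref{product lemma} from the function in Lemma \ref{separated lemma}.
\end{proof}

\begin{cor}\label{det cor}
Suppose that $W$ is the sum of a smooth function and a finite rank operator with smooth kernel. Then
\[
\log\det P=\log\det M+\Tr(WM^{-1-z})\big|_{z=0}+\log{\det}_2B.
\]
\end{cor}

\begin{proof}
By Subsection \ref{zeta subsection}, $\Lambda$ is meromorphic and regular at $0$. By Theorem \ref{comparison thm}, $\log\det P$ is minus the derivative of $\Tr(B^{-z}A^{-z})$ at $0$. By Lemma \ref{separated lemma}, this is $-\Lambda'(0)+\log\det_2B$.
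\end{proof}

\subsection{Removing the conformal factor}

\begin{lem}\label{conformal lemma}
We have
\[
\detp\Delta_g=\frac{\int_Xu^6\,d\sigma}{\int_Xu^2\,d\sigma}\;\detp H.
\]
\end{lem}

\begin{proof}
Let $w:=\log u$ and $Q_\theta:=u^{-2\theta}Hu^{-2\theta}$ for $0\le\theta\le1$. Then $Q_0=H$, $Q_1\cong\Delta_g$ and $\ker Q_\theta=\mathbb Cu^{1+2\theta}$. Since $\partial_\theta Q_\theta=-2(wQ_\theta+Q_\theta w)$, for large $\Re(z)$ we have
\[
\Tr(Q_1^{-z})-\Tr(Q_0^{-z})=4z\int_0^1\Tr(wQ_\theta^{-z})\,d\theta.
\]
The expansion \eqref{heat expansion} is uniform in $\theta$, so this identity persists near $z=0$. Differentiating at $0$ and using \eqref{value at zero}, we obtain
\[
\log\detp Q_1-\log\detp Q_0=\int_0^1\frac{\int4w\,u^{2+4\theta}\,d\sigma}{\int u^{2+4\theta}\,d\sigma}\,d\theta=\log\frac{\int u^6\,d\sigma}{\int u^2\,d\sigma}.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{formula thm} and \ref{bound thm}}

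\begin{proof}[Proof of Theorem \ref{formula thm}]
Let $Y:=M^{-1/2}HM^{-1/2}$. Then $Y\ge0$ and $Y-1\in\mathcal L_2$. The kernel of $Y$ is spanned by the unit vector $e_0:=\langle Mu,u\rangle^{-1/2}M^{1/2}u$.

We apply Corollary \ref{det cor} to $P:=H+\Pi_{\ker H}$, for which $\det P=\detp H$. Here
\[
W=q-(M-\Delta)+\Pi_{\ker H},\qquad B=Y+\eta\otimes\eta,\qquad\eta:=\frac{M^{-1/2}u}{\|u\|}.
\]
Therefore
\[
\Tr(WM^{-1-z})\big|_{z=0}=\int q\mu_M\,d\sigma-\Tr\big((M-\Delta)M^{-1-z}\big)\big|_{z=0}+\|\eta\|^2.
\]
Apply \eqref{rank one} with $1+K=Y+\varepsilon\,e_0\otimes e_0$ and let $\varepsilon\downarrow0$. This gives
\[
{\det}_2B=e^{1-\|\eta\|^2}\,|\langle\eta,e_0\rangle|^2\prod_{j\ge1}\nu_je^{1-\nu_j},\qquad|\langle\eta,e_0\rangle|^2=\frac{\|u\|^2}{\langle Mu,u\rangle}.
\]
The two terms containing $\|\eta\|^2$ cancel, and we arrive at
\[
\log\detp H=C_M+\int q\mu_M\,d\sigma+\log\frac{\|u\|^2}{\langle Mu,u\rangle}-\sum_{j\ge1}\phi(\nu_j),
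\]
where $C_M:=\log\det M+1-\Tr((M-\Delta)M^{-1-z})|_{z=0}$. Lemma \ref{conformal lemma} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound thm}]
Take $M=\Delta+\kappa$ with $\kappa\ge1$. Let $p_t$ be the heat kernel of $\Delta$ with respect to $dV_{g_0}$. The Mellin transform gives
\[
\frac{\mu_M(x)}{\Vol(g_0)}=-\frac{\sqrt\kappa}{4\pi}+\int_0^\infty e^{-\kappa t}\big(p_t(x,x)-(4\pi t)^{-3/2}\big)\,dt.
\]
By \eqref{heat expansion}, the integral is $O(\kappa^{-1/2})$, uniformly in $x$. Fix $\kappa$ so large that $\mu_M<0$ everywhere. With $w=\log u$, integration by parts yields
\[
\int q\mu_M\,d\sigma=\int\big(\mu_M|\nabla w|^2-\nabla\mu_M\cdot\nabla w\big)\,d\sigma\le\int\frac{|\nabla\mu_M|^2}{4|\mu_M|}\,d\sigma,
\]
and the right hand side does not depend on $u$. By the Sobolev embedding $H^1(X)\subset L_6(X)$,
\[
\frac{\int u^6\,d\sigma}{\langle Mu,u\rangle}\le C\Big(\int u^6\,d\sigma\Big)^{2/3}=C\Big(\frac{\Vol(g)}{\Vol(g_0)}\Big)^{2/3}.
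\]
Since $\phi\ge0$, the assertion follows from \eqref{formula eq}.
\end{proof}

\section{The sharp inequality on the three-sphere}\label{sphere section}

In this section $X=S^3$ and $g_0$ is the round metric. We choose the model operator, normalise $u$ by a M\"obius transformation, and then estimate four of the eigenvalues $\nu_j$.

\subsection{A model operator with vanishing mass}

Let
\[
\alpha:=\frac{24}{35},\qquad\beta:=\frac{32}5,\qquad M:=\alpha\Pi_0+\beta\Pi_1+\sum_{l\ge2}l(l+2)\Pi_l.
\]
The constant $\alpha$ is the largest for which $\alpha^{-1}M\ge\frac43L$ on the harmonics of degree at least $2$. The constant $\beta$ is then fixed by the requirement that the mass vanish.

\begin{lem}\label{model lemma}
We have $\mu_M=0$. Moreover,
\begin{equation}\label{M controls E}
\alpha^{-1}\langle Mu,u\rangle\ge\mathcal E(u)+\tfrac{13}3\|\Pi_1u\|^2.
\end{equation}
\end{lem}

\begin{proof}
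By rotation invariance, $\mu_M$ is constant and equals $\Tr(M^{-s})|_{s=1}$. Putting $n=l+1$, we have
\[
\Tr(\Delta^{-s})=\sum_{n\ge2}n^{2-2s}+\sum_{n\ge2}n^{2-2s}\big((1-n^{-2})^{-s}-1\big).
\]
The first sum is $\zeta_{\mathrm R}(2s-2)-1$, where $\zeta_{\mathrm R}$ is the Riemann $\zeta$-function. Its value at $s=1$ is $-\frac32$. The second sum converges for $\Re(s)>\frac12$, and at $s=1$ it equals $\sum_{n\ge2}(n^2-1)^{-1}=\frac34$. Thus
\[
\mu_M=-\frac34-\frac43+\frac1\alpha+\frac4\beta=-\frac{25}{12}+\frac{35}{24}+\frac{15}{24}=0.
\]

For \eqref{M controls E} we compare the eigenvalues of $\alpha^{-1}M$ and of $1+\frac43\Delta$. In degree $0$ both equal $1$. In degree $1$ they are $\frac{28}3$ and $5$. In degree $l\ge2$ they are $\frac{35}{24}\lambda$ and $1+\frac43\lambda$, where $\lambda=l(l+2)\ge8$, and their difference is $\frac18\lambda-1\ge0$.
\end{proof}

For $y>0$ we set
\[
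\gamma(y):=\begin{cases}\phi(1/y)=\log y+y^{-1}-1,&y\ge1,\\0,&y\le1.\end{cases}
\]
This is a non-decreasing $C^1$ function, and it is strictly increasing on $[1,\infty)$.

\begin{lem}\label{deficit lemma}
For every $g=u^4g_0$,
\begin{equation}\label{deficit}
\log\frac{6\,\detp\Delta_{g_0}}{\overline R_g\,\detp\Delta_g}=\log\frac{\langle Mu,u\rangle}{\alpha\,\mathcal E(u)}+\sum_{j\ge1}\phi(\nu_j)-4\gamma(\beta/3).
\end{equation}
\end{lem}

\begin{proof}
When $u=1$ we have $H=\Delta$ and $\langle Mu,u\rangle=\alpha$. In this case four of the $\nu_j$ equal $3/\beta$ and the others equal $1$. Subtract \eqref{formula eq} for $u$ from \eqref{formula eq} for the constant function $1$, and use $\mu_M=0$ and \eqref{mean curvature}.
\end{proof}

\subsection{Balancing the conformal factor}

\begin{lem}\label{balance lemma}
Every metric conformal to $g_0$ is carried by a M\"obius transformation to a metric $u^4g_0$ with
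\begin{equation}\label{balanced}
\langle Mu,ux_i\rangle=0,\qquad1\le i\le4.
\end{equation}
\end{lem}

\begin{proof}
Let $g=u^4g_0$. For $p\in\mathbb R^4$ with $|p|<1$, consider the M\"obius transformation of $S^3$ given by
\[
T_p(x):=p+J_p(x)(x+p),\qquad J_p(x):=\frac{1-|p|^2}{|x+p|^2}.
\]
It satisfies $T_p^*g_0=J_p^2g_0$. Define $u_p$ by $(u_p\circ T_p)J_p^{1/2}=u$, so that $T_p^*(u_p^4g_0)=g$. The vector
\[
\Xi(p):=\big(\langle Mu_p,u_px_i\rangle\big)_{i=1}^4
\]
depends continuously on $p$.

Let $p\to p_0\in S^3$. Then $T_p(x)\to p_0$ and $J_p(x)\to0$ for $x\ne-p_0$. Since $\int J_p^3\,d\sigma=1$, it follows that $\|u_p\|^2=\int u^2J_p^2\,d\sigma\to0$. The operator $M-L$ is bounded, so we may replace $M$ by $L$ in $\Xi(p)$ at the cost of $o(1)$. The measure $uLu\,d\sigma$ is a fixed multiple of $R_g\,dV_g$, and $T_p$ carries it to $u_pLu_p\,d\sigma$. Hence
\[
\Xi(p)=\int T_p\,uLu\,d\sigma+o(1)\to\langle Lu,u\rangle\,p_0.
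\]
Thus $\Xi$ extends continuously to the closed ball, and on the boundary it is a positive multiple of the identity. By Brouwer's theorem it vanishes at an interior point.
\end{proof}

The left hand side of \eqref{deficit} is invariant under isometries and under scaling. From now on we therefore assume \eqref{balanced} and $\|u\|=1$.

\subsection{Reduction to $4\times4$ matrices}

Define a vector $b\in\mathbb R^4$ and real symmetric matrices $\mathsf s,\mathsf h,\mathsf m$ by
\begin{align*}
b_i&:=\int ux_i\,d\sigma,&\mathsf s_{ij}&:=\int u^2x_ix_j\,d\sigma,\\
\mathsf h_{ij}&:=\langle H(ux_i),ux_j\rangle,&\mathsf m_{ij}&:=\langle M(ux_i),ux_j\rangle.
\end{align*}
The matrix $\mathsf s$ is positive definite and has trace $1$. By \eqref{ground state}, $\mathsf h=1-\mathsf s$. In particular $0<\mathsf h<1$ and $\Tr\mathsf h=3$. We also set
\[
D:=\|\nabla u\|^2,\qquad\tau:=\|\Pi_1u\|^2=4|b|^2.
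\]
Since $u>0$, for every unit vector $\xi$ we have $\xi\cdot b\le\|(\xi\cdot x)_+\|=8^{-1/2}$. Hence
\begin{equation}\label{tau bound}
0\le\tau\le\tfrac12.
\end{equation}
Let $y_1\ge\cdots\ge y_4>0$ be the eigenvalues of $\mathsf h^{-1/2}\mathsf m\,\mathsf h^{-1/2}$.

\begin{lem}\label{minmax lemma}
We have $\sum_{j\ge1}\phi(\nu_j)\ge\sum_{j=1}^4\gamma(y_j)$.
\end{lem}

\begin{proof}
By \eqref{balanced}, the four vectors $M^{1/2}(ux_i)$ are orthogonal to the kernel of $Y=M^{-1/2}HM^{-1/2}$. Their Gram matrix is $\mathsf m$, and the matrix of the quadratic form of $Y$ on them is $\mathsf h$. So the compression of $Y$ to their span has eigenvalues $y_1^{-1}\le\cdots\le y_4^{-1}$.

Recall that $Y-1$ is compact. If $y_j>1$, the min-max principle shows that the $j$th smallest nonzero eigenvalue of $Y$ exists and is at most $y_j^{-1}$. The assertion follows because $\phi$ is non-negative and decreases on $(0,1]$.
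\end{proof}

We need two lower bounds for the sum of the $\gamma(y_j)$. The first is sharp at $u=1$.

\begin{lem}\label{near lemma}
We have
\[
\sum_{j=1}^4\gamma(y_j)\ge4\gamma(\beta/3)+\tfrac{15}7\log\big(1-\tfrac{25}{112}\tau\big).
\]
If $\tau=0$ and equality holds, then $\Tr\mathsf m=\beta$.
\end{lem}

\begin{proof}
Since $\beta\le8$, we have $M\ge\beta-(\beta-\alpha)\Pi_0$. Therefore
\[
\mathsf m\ge\mathsf m':=\beta\mathsf s-(\beta-\alpha)\,bb^{T}.
\]
By the Cauchy--Schwarz inequality $bb^T\le\mathsf s$, so $\mathsf m'$ is positive definite. Let $y_j'$ and $y_j''$ be the eigenvalues of $\mathsf h^{-1/2}\mathsf m'\mathsf h^{-1/2}$ and of $\beta\,\mathsf h^{-1/2}\mathsf s\,\mathsf h^{-1/2}$, in decreasing order. Then $y_j'\le y_j$ and $y_j'\le y_j''$. By Lemma \ref{app lemma}(i),
\[
\sum_j\gamma(y_j)\ge\sum_j\gamma(y_j')\ge\sum_j\gamma(y_j'')+\frac{15}7\log\prod_j\frac{y_j'+\beta}{y_j''+\beta}.
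\]
Because $\mathsf s+\mathsf h=1$, the product equals
\[
\frac{\det(\mathsf m'+\beta\mathsf h)}{\det(\beta\mathsf s+\beta\mathsf h)}=1-\frac{\beta-\alpha}{\beta}|b|^2=1-\frac{25}{112}\tau.
\]
If $s_j$ are the eigenvalues of $\mathsf s$, then $y_j''=\beta s_j/(1-s_j)$ and $\sum_js_j=1$. By Lemma \ref{app lemma}(ii) and Jensen's inequality, $\sum_j\gamma(y_j'')\ge4\gamma(\beta/3)$, with equality only if every $s_j$ equals $\frac14$. This proves the inequality.

Suppose that $\tau=0$ and that equality holds. Then $\mathsf s=\frac14$, $\mathsf h=\frac34$ and $y_j\ge y_j''=\beta/3>1$. As $\gamma$ is strictly increasing on $[1,\infty)$, every $y_j$ equals $\beta/3$. Hence $\mathsf m=\beta/4$.
\end{proof}

The second bound applies when $D$ is large. It rests on the following estimate of the trace.

\begin{lem}\label{trace lemma}
We have
\[
y_1+y_2+y_3\ge\Tr\mathsf m\ge\beta+\tfrac{23}{40}D-\tfrac{17}8\tau.
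\]
\end{lem}

\begin{proof}
Let $v_j$ be orthonormal eigenvectors of $\mathsf h^{-1/2}\mathsf m\,\mathsf h^{-1/2}$. Then $\Tr\mathsf m=\sum_jy_j\langle\mathsf hv_j,v_j\rangle$. The coefficients $\langle\mathsf hv_j,v_j\rangle$ lie in $[0,1]$ and sum to $3$. This gives the first inequality.

For the second, note that $M\ge\Delta+\frac{17}5\Pi_1$. Since $\sum_ix_i\nabla x_i=0$ and $\sum_i|\nabla x_i|^2=3$,
\[
\sum_i\|\nabla(ux_i)\|^2=D+3.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_i\|\Pi_1(ux_i)\|^2\ge4\sum_i\Big(\int ux_i^2\,d\sigma\Big)^2\ge\Big(\int u\,d\sigma\Big)^2.
\]
Finally, $D\ge3\tau+8\sum_{l\ge2}\|\Pi_lu\|^2$, and so
\[
\Big(\int u\,d\sigma\Big)^2=1-\tau-\sum_{l\ge2}\|\Pi_lu\|^2\ge1-\frac58\tau-\frac D8.
\]
Altogether, $\Tr\mathsf m\ge D+3+\frac{17}5\big(1-\frac58\tau-\frac18D\big)$, as required.
\end{proof}

\begin{lem}\label{far lemma}
If $D\ge\frac{19}4$, then $\sum_{j=1}^4\gamma(y_j)>4\gamma(\beta/3)$.
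\end{lem}

\begin{proof}
By Lemma \ref{trace lemma} and \eqref{tau bound},
\[
y_1+y_2+y_3\ge\frac{32}5+\frac{23}{40}\cdot\frac{19}4-\frac{17}{16}=8.06875.
\]
We apply Lemma \ref{app lemma}(iii). If $\frac15(y_j-\frac76)\ge0.91$ for some $j$, then $\gamma(y_j)\ge0.91$. Otherwise
\[
\sum_{j=1}^3\gamma(y_j)\ge\tfrac15(8.06875-3.5)>0.91.
\]
In both cases the sum is at least $0.91$, whereas $4\gamma(\beta/3)<0.906$.
\end{proof}

\subsection{Proofs of Theorem \ref{main thm} and Corollary \ref{main cor}}

\begin{proof}[Proof of Theorem \ref{main thm}]
Let $\delta$ denote the left hand side of \eqref{deficit}. We must show that $\delta\ge0$, and that $\delta=0$ only when the balanced factor $u$ is constant. We have $\mathcal E(u)=1+\frac43D$. By Lemmas \ref{model lemma}, \ref{deficit lemma} and \ref{minmax lemma},
\begin{equation}\label{final}
\delta\ge\log\Big(1+\frac{13\tau}{3+4D}\Big)+\sum_{j=1}^4\gamma(y_j)-4\gamma(\beta/3).
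\end{equation}
If $D\ge\frac{19}4$, then $\delta>0$ by Lemma \ref{far lemma}.

If $D\le\frac{19}4$, then $3+4D\le22$, and Lemma \ref{near lemma} gives
\[
\delta\ge\log\big(1+\tfrac{13}{22}\tau\big)+\tfrac{15}7\log\big(1-\tfrac{25}{112}\tau\big).
\]
By \eqref{tau bound} and Lemma \ref{app lemma}(iv), the right hand side is non-negative, and it vanishes only at $\tau=0$. Hence $\delta\ge0$.

Suppose that $\delta=0$. Then $\tau=0$, and by \eqref{final} equality holds in Lemma \ref{near lemma}. So $\Tr\mathsf m=\beta$. Lemma \ref{trace lemma} now forces $D=0$, that is, $u$ is constant. Conversely, constant multiples of M\"obius pullbacks of $g_0$ give equality, because $\delta$ is invariant under isometries and scaling.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main cor}]
Write $g=u^4g_0$ with $\int u^6\,d\sigma=1$. By \eqref{mean curvature} and \eqref{sobolev}, $\overline R_g\ge6$. Theorem \ref{main thm} gives
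\[
\detp\Delta_g\le\frac6{\overline R_g}\,\detp\Delta_{g_0}\le\detp\Delta_{g_0}.
\]
If the two determinants are equal, then equality holds in Theorem \ref{main thm}, and the volume constraint makes the constant multiple equal to $1$. The converse is clear.
\end{proof}

\appendix
\section{Elementary inequalities}

We collect here the properties of $\gamma$ which were used in Section \ref{sphere section}. Recall that $\beta=\frac{32}5$ and that $\gamma'(y)=(y-1)/y^2$ for $y\ge1$.

\begin{lem}\label{app lemma}\leavevmode
\begin{enumerate}[{\rm(i)}]
\item The function $y\mapsto\gamma(y)-\frac{15}7\log(y+\beta)$ decreases on $(0,\infty)$.
\item The function $G(s):=\gamma\big(\frac{\beta s}{1-s}\big)$ is convex on $(0,1)$, and strictly convex near $s=\frac14$.
\item We have $4\gamma(\beta/3)<0.906$, and $\gamma(y)\ge\min\{\frac15(y-\frac76),\,0.91\}$ for all $y>0$.
\item For $0<\tau\le\frac12$ we have $\log(1+\frac{13}{22}\tau)+\frac{15}7\log(1-\frac{25}{112}\tau)>0$.
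\end{enumerate}
\end{lem}

\begin{proof}
(i) This is clear on $(0,1]$. For $y\ge1$, put $x=1/y$. Then
\[
(y+\beta)\gamma'(y)=(1-x)(1+\beta x)\le\frac{(1+\beta)^2}{4\beta}=\frac{1369}{640}<\frac{15}7.
\]

(ii) The function $G$ is $C^1$, and it vanishes for $s\le1/(1+\beta)$. For larger $s$,
\[
G''(s)=-\frac1{s^2}+\frac1{(1-s)^2}+\frac5{16s^3}=\frac{(3s-1)^2}{4s^3(1-s)^2}+\frac1{16s^3}>0.
\]

(iii) We have $\gamma(\beta/3)=\log\frac{32}{15}-\frac{17}{32}=0.22643\ldots$, which gives the first claim. The second is trivial for $y\le1$. For $y\ge5.7$ it follows from $\gamma(5.7)=0.9159\ldots$.

On $[1,5.7]$, the function $\gamma(y)-\frac15(y-\frac76)$ has derivative $-(y^2-5y+5)/(5y^2)$. Its minimum is therefore attained at $y=\frac12(5-\sqrt5)$ or at $y=5.7$. At the first point $\gamma>0.047$ and the linear function is less than $0.044$. At the second, $\gamma>0.915$ and the linear function is less than $0.907$.

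(iv) The left hand side is concave in $\tau$ and vanishes at $0$. At $\tau=\frac12$ it equals
\[
\log\frac{57}{44}-\frac{15}7\log\frac{224}{199}>0.258-0.254>0.\qedhere
\]
\end{proof}

\end{document}
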